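# Profile and Speed of a Fast Mining Blockchain with Finitely Many Miners

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowden, Gazi, de Gier and Taylor (2026) introduced a Markov model of a fast mining blockchain and proved that its infinite-miner limit converges to a travelling wave. We extend this theorem to the random $N$-miner system: its height profile converges to the same wave when $N$ and $t$ tend to infinity in any manner. We then determine the speed of the $N$-miner system up to an error $o((\log N)^{-3})$. The expansion contains the Brunet–Derrida correction, the $3\log\log N$ term conjectured by Brunet, Derrida, Mueller and Munier (2006), and a further constant, which we express through the tail of the wave.

## 1. Introduction

A miner in a blockchain network lengthens its chain either by finding a block or by adopting a longer chain from another miner. When these events occur at comparable rates $\lambda$ and $\omega$, the heights of the $N$ chains spread out and advance as a random front.

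Bowden, Gazi, de Gier and Taylor [7] analysed this front by first letting $N\to\infty$. They proved that the resulting deterministic profile converges, as $t\to\infty$, to a travelling wave $\Phi$ of speed $v_0$, where
$$v_0=\lambda e^{\gamma},\qquad \lambda e^{\gamma}(1-\gamma)=\lambda-\omega,\qquad \gamma>0. \tag{1.1}$$
They also obtained, by formal matched asymptotics, a correction of order $(\log N)^{-2}$ to the speed $v_N$ of the finite system.

We work with the finite system throughout. Theorem 12 shows that its centred profile converges uniformly to $\Phi$, in probability, as $\min(N,t)\to\infty$. Theorem 15 shows that
$$v_N=v_0-\frac{\pi^2\gamma v_0}{2\,\bigl(\log N+3\log\log N+\kappa+o(1)\bigr)^2} \tag{1.2}$$
and identifies the constant $\kappa$.

The convergence $v_N\to v_0$ is due to Baryshnikov and Stolyar [1]. The term $3\log\log N$ was predicted in [9] for noisy fronts in the Fisher-KPP class. We know of no earlier proof of it for the asymptotic speed of any such front, and of no prediction for $\kappa$. Remarks 13 and 16 discuss related work. Apart from textbook facts, our proofs use only the convergence theorem of [7].

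### 1.1. Outline of paper

Section 2 recalls the model and collects comparison results. Section 3 expresses $v_N$ through a product functional and proves uniform estimates in equilibrium. Section 4 proves convergence of the profile, and Section 5 proves (1.2). Four technical lemmas are proved in the Appendix.

## 2. Height dynamics and the limiting wave

Fix $\lambda,\omega>0$. Constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $\lambda$ and $\omega$ unless indicated otherwise.

### 2.1. The model

The state is the vector of heights $h\in\mathbb Z^N$. Each $h_i$ increases by one at rate $\lambda$. For each pair with $h_i<h_j$, the height $h_i$ jumps to $h_j$ at rate $\omega/(N-1)$. We write
$$U_n=\tfrac1N\#\{i:h_i>n\},\qquad \varphi^N_n=1-U_n,\qquad n\in\mathbb Z .$$

Suppose that during a unit time interval no block is mined and every ordered pair communicates. Then all heights are equal at the end of the interval. These events are independent over disjoint intervals and have positive probability, and $\max h_i-\min h_i$ is at most the number of blocks mined since the last of them. Hence the chain modulo common integer shifts has a unique stationary law, which we call *equilibrium*, and $\max h_i-\min h_i$ is integrable under it. By the ergodic theorem, the mean height grows almost surely at a deterministic speed $v_N$, equal to its expected increment per unit time in equilibrium.

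### 2.2. The limiting wave

The limiting equation for $U$ is
$$\dot u_n=\lambda(u_{n-1}-u_n)+\omega u_n(1-u_n),\qquad n\in\mathbb Z. \tag{2.1}$$
All solutions considered take values in $[0,1]$. Let $u^*$ be the solution with $u^*_n(0)=\mathbf 1_{n<0}$. We use the convergence theorem of [7, Section 4] in the following form.

**Theorem 1** (Bowden–Gazi–de Gier–Taylor). *There are a smooth strictly increasing function $\Phi$, with $\Phi(-\infty)=0$, $\Phi(\infty)=1$ and*
$$v_0\Phi'(z)=\lambda\bigl(\Phi(z)-\Phi(z-1)\bigr)+\omega\Phi(z)(1-\Phi(z)), \tag{2.2}$$
*and times $t_n\to\infty$, such that $1-u^*_{n+k}(t_n+s)\to\Phi(k-v_0s)$ for all $k\in\mathbb Z$ and $s\in\mathbb R$.*

Put $W=1-\Phi$. Then $W(n-v_0t-x)$ solves (2.1) for every $x\in[-\infty,\infty]$.

**Lemma 2** (Tail of the wave). *Exactly one translate of $\Phi$ has the following property: for some $A>0$ and $\delta\in(0,\gamma/2)$, the function $\varrho(z)=W(z)-Aze^{-\gamma z}$ satisfies $|\varrho|+|\varrho'|\le Ce^{-(\gamma+2\delta)z}$ on $z\ge0$. For this translate,*
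$$\omega\int_{\mathbb R} e^{\gamma z}W^2\,dz=\frac{v_0A}{2},\qquad \omega\int_{\mathbb R} ze^{\gamma z}W^2\,dz=\frac{v_0A}{6}. \tag{2.3}$$

*Proof.* See Section A.1. ∎

From now on $\Phi$ denotes this translate. This choice defines the constant $A$.

### 2.3. Comparison results

**Lemma 3** (Properties of solutions). *The flow of (2.1) preserves order and is continuous for the product topology. Moreover:*

1. *If $u_n(0)\le\tilde u_n(0)$ for all $n>y$, then $u_n(t)\le\tilde u_n(t)+Ct^{-1/2}e^{-\gamma(n-y-v_0t)}$ for all $n$ and $t>0$.*
2. *If $u(0)$ is nonincreasing and equals $1$ for all sufficiently negative $n$, then for all $n$, $t\ge0$ and $d\in\mathbb R$,*
$$\lambda t\,u_{n-1}(t)\le(v_0t+d)\,u_n(t)+\gamma^{-1}e^{-\gamma d}.$$
3. *If $u(0)=U(0)$, then for any initial state*
$$\mathbb P\Bigl(\sup_n|U_n(t)-u_n(t)|>2N^{-1/8}\Bigr)\le Ce^{Ct}N^{-1/4}.$$

*Proof.* See Section A.2. ∎

For nonincreasing sequences, write $u\preceq u'$ if there are no integers $m$ and $n<n'$ with $u'_{n+m}>u_n$ and $u'_{n'+m}<u_{n'}$. This is a lattice form of the steepness order of [14]. It is closed under pointwise limits and unaffected by shifting either sequence.

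A *local limit* is a limit in law in $[0,1]^{\mathbb Z}$ of $(U_{m+n}(t))_n$ along a sequence $N,t\to\infty$. Here the initial states are arbitrary and the integers $m$ may be random.

**Lemma 4** (Steepness). *Two $N$-miner systems, the first started from equal heights, can be coupled so that $U(t)\preceq U'(t)$ for all $t$. Every local limit is almost surely of the form $u_n=W(n-\sigma_n)$, with $\sigma_n\in[-\infty,\infty]$ nondecreasing in $n$.*

*Proof.* The relation holds at time $0$. As in [10], attach the clocks to ranks, which we count from the top, and use the same clocks in both systems. Fix a shift $m$ and put $P_n=NU_n$ and $P'_n=NU'_{n+m}$.

Propagation from rank $k$ to rank $l>k$ applies the nondecreasing map $P\mapsto P+\mathbf 1_{k\le P<l}$ to every entry. It therefore creates no new strict inequality between $P_n$ and $P'_n$.

Mining at rank $k$ raises $P_n$ by one exactly when $P_n<k\le P_{n-1}$. If it creates the inequality $P'_n>P_n$, then beforehand $P'_{n-1}\ge k>P_{n-1}$. The same holds with the two systems exchanged. So a forbidden pair $n<n'$ after the move comes from the same two signs at sites $\tilde n\le n\le n'-1\le\tilde n'$ before it. These sites are distinct because their signs differ, so they already formed a forbidden pair. This proves the first claim.

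Now compare the system at time $t$ with one started from equal heights at time $t-s$. By Lemma 3(3), a local limit almost surely satisfies $u^*(s)\preceq u$ for all rational $s>0$. Theorem 1 then gives $W(\cdot-x)\preceq u$ for all real $x$. This excludes $\sigma_n>x>\sigma_{n'}$ for $n<n'$. ∎

## 3. Uniform estimates in equilibrium

In this section $N$ is large and the chain is in equilibrium.

### 3.1. A truncated wave

Define $L$ and $\beta$ by
$$Ne^{-\gamma L}=L^{-3},\qquad \beta=\pi/L,$$
where $L$ is the large root. Thus $\gamma L=\log N+3\log\log N-3\log\gamma+o(1)$.

Let $v(\zeta)=(\lambda(e^\zeta-1)+\omega)/\zeta$. On $\zeta>0$ it has its unique minimum $v_0$ at $\gamma$, and $v''(\gamma)=v_0/\gamma$. The implicit function theorem, applied to $\beta^{-1}\operatorname{Im}v(\alpha+i\beta)$, gives $\alpha=\gamma+O(L^{-2})$ such that $c:=v(\alpha+i\beta)$ is real. Then
$$c=v_0-\frac{\pi^2v_0}{2\gamma L^2}+O(L^{-4}). \tag{3.1}$$
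Put
$$\mathcal Af(z)=cf'(z)+\lambda\bigl(f(z-1)-f(z)\bigr)+\omega f(z),\qquad w(z)=Ae^{-\alpha z}\frac{\sin\beta z}{\beta},$$
so that $\mathcal Aw=0$. Define
$$W_L(z)=\begin{cases}W(z),&z\le0,\\[2pt] W(z)\,e^{(\gamma-\alpha)z}\dfrac{\sin\beta z}{\beta z},&0<z<L,\\[2pt] 0,&z\ge L.\end{cases}$$
We also set
$$\Phi_L=1-W_L,\quad \psi=-\log\Phi_L,\quad q(z)=\min(1,e^{-(\gamma+\delta)z}),\quad \chi(z)=\lambda w(z-1)\mathbf 1_{L<z<L+1}.$$

**Lemma 5** (Properties of $W_L$). *The function $W_L$ is Lipschitz and nonincreasing. With derivatives understood almost everywhere:*

1. *$W_L\asymp(1+z)(1-z/L)e^{-\gamma z}$ on $[0,L]$, and $C^{-1}\min(\psi,1)\le-\psi'\le C$ on $\mathbb R$.*
2. *$|\psi-w|\le Cq$ and $|\psi'+\gamma\psi|\le Ce^{-\gamma z}$ on $[0,L]$.*
3. *$(\mathcal AW_L-\omega W_L^2)/\Phi_L=\chi+O(L^{-2}q)$ on $\mathbb R$.*

*Proof.* See Section A.3. ∎

Treating $z\le(2/\delta)\log L$ and larger $z$ separately, we obtain
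$$e^{-\gamma z}\le CW_L(z)/\log L+L^2q(z),\qquad 0\le z\le 3L/4. \tag{3.2}$$

### 3.2. Stationarity identities

For $x\in\mathbb R$ put $z_i=x-h_i$ and $y_i=L-z_i$. We always use $y$ for $L-z$. For the values of $x$ that matter, most miners will turn out to lie near $y=0$. Define the following functions of $(x,h)$:
$$S(f)=\sum_if(z_i),\qquad \nu(f)=\frac{2\omega}{N-1}\sum_{i<j}f(z_i\vee z_j),\qquad Z=S(\psi),\qquad \Pi=e^{-Z}=\prod_i\Phi_L(z_i).$$
For a function $G$ of $(z_i)_i$, write
$$\langle G\rangle=\mathbb E\int_{\mathbb R}\Pi\,G\,dx .$$
Clearly $\langle S(|f|)\rangle\le N\int|f|$ and $\langle\nu(|f|)\rangle\le\omega N\int|f|$. By Lemma 5(1), $-\partial_xZ\ge C^{-1}\min(Z,1)$. Hence, for every $h$ and every $G\ge0$ with $G(0)=0$,
$$\int\Pi\,G(Z)\,dx\le C\int_0^\infty e^{-\zeta}G(\zeta)(1+\zeta^{-1})\,d\zeta. \tag{3.3}$$

Let $\mathcal L$ be the generator of $h$, and let $\mathcal G=\mathcal L+c\,\partial_x$. Put
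$$R=\frac{\mathcal G\Pi}{\Pi},\qquad K=\langle\nu(W_L)\rangle+L^{-3},\qquad Q=\langle S(q)\rangle,\qquad \|f\|=\sup\frac{|f|}{\sqrt q}.$$
Both $K$ and $Q$ are finite, since $\Phi_L$ decays exponentially at $-\infty$.

**Lemma 6.** *We have*
$$v_N=c-\langle R\rangle,\qquad R=\nu(W_L)-S(\chi)+O\bigl(L^{-2}S(q)+Z^2/N\bigr). \tag{3.4}$$
*Let $f$ be Lipschitz with $\|f\|+\|f'\|<\infty$. Let $H(0)=0$, let $|H'|\le m$, and let $H'$ be $1$-Lipschitz. Then*
$$\Bigl|\bigl\langle H'(S(f))\,\bigl(S(\mathcal Af)-\nu(f)\bigr)\bigr\rangle\Bigr|\le m\langle|S(f)R|\rangle+C\bigl(m\|f\|+\|f\|^2\bigr)Q. \tag{3.5}$$

*Proof.* Let $F(h)=\int(\mathbf 1_{x>0}-\Pi)\,dx$. This is the mean of $\max_i(h_i+\zeta_i)$, where the $\zeta_i$ are independent with distribution function $\Phi_L$. It commutes with shifts of $h$, and $F-\max h_i$ is bounded for fixed $N$. Therefore $v_N=\mathbb E\,\mathcal LF=c-\langle R\rangle$.

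Consider a pair with $z_i\le z_j$, and abbreviate $\Phi_i=\Phi_L(z_i)=1-W_i$. Propagation multiplies $\Pi$ by $\Phi_i/\Phi_j$, and
$$\Phi_i/\Phi_j-1=-W_i-W_j+W_j(1+\Phi_i/\Phi_j).$$
The last term is $2W_j+O(W_iW_j)$, and it contributes $\nu(W_L)+O(Z^2/N)$ to $R$. The first two terms contribute $-\omega S(W_L)$. Together with mining and $c\,\partial_x$, they give $-S\bigl((\mathcal AW_L-\omega W_L^2)/\Phi_L\bigr)$. Lemma 5(3) now proves (3.4).

Similarly, $f(z_i)-f(z_j)=f(z_i)+f(z_j)-2f(z_j)$ gives $\mathcal GS(f)=S(\mathcal Af)-\nu(f)$. For $\Psi=\Pi H(S(f))$, the integral $\int\Psi\,dx$ is a bounded shift-invariant function of $h$, and $\int\partial_x\Psi\,dx=0$. Stationarity thus gives
$$\mathbb E\int\mathcal G\Psi\,dx=0. \tag{3.6}$$
Assign each jump to the miner $i$ who mines or sends. The jumps assigned to $i$ have total rate at most $\lambda+\omega$, and their increments satisfy
$$|\Delta\Pi|\le C\,\Pi\sqrt{q(z_i)},\qquad|\Delta S(f)|\le C\|f\|\sqrt{q(z_i)}. \tag{3.7}$$
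Consequently
$$\mathcal G\Psi=\Pi\Bigl[H(S(f))R+H'(S(f))\,\mathcal GS(f)+O\bigl((m\|f\|+\|f\|^2)S(q)\bigr)\Bigr],$$
and (3.5) follows from (3.6). ∎

**Remark 7.** Products of travelling waves over the particles of a branching process go back to McKean [16]. The profile $w$ comes from [8]. Strips of width proportional to $\log N+3\log\log N$ appear in [9], and in the rigorous work [4, 15] on branching Brownian motion. Locating a noisy front by a wave-shaped weight resembles the approach of Hallatschek [11].

### 3.3. Preliminary estimates

The first estimate controls the noise created by the leading miners.

**Lemma 8.** *We have $\langle|R|\rangle\le CK$ and $Q+\langle(1+Z)|R|\rangle\le CK\log^2L$. Moreover, $\int\Pi(1+Z)|R|\,dx\le C$ for every $h$.*

*Proof.* Let $S_*=S(e^{-\gamma z}\mathbf 1_{z>L-1})$. Both $S_*$ and $\int S_*\,dx$ are at most $CL^{-3}$. Since $q\le CW_L+e^{-\gamma z}\mathbf 1_{z>L-1}$, we have $S(q)\le CZ+S_*$ and $\langle\nu(q)\rangle\le CK$. By (3.4),
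$$|R|\le C(Z+Z^2+S_*),\qquad\langle|R|\rangle\le C(K+L^{-2}Q).$$
The last assertion of the lemma now follows from (3.3). Splitting at $Z=\log^2L$ and using (3.3) again gives
$$J_0:=\langle(1+Z)|R|\rangle\le C(K+L^{-2}Q)\log^2L. \tag{3.8}$$

Identity (3.6) also holds for $\Psi=\Pi Z=-\Pi\log\Pi$. Each jump multiplies $\Pi$ by some $\tau\in(0,1]$, and
$$\mathcal G(\Pi Z)=\Pi(Z-1)R-\Pi\sum_{\text{jumps}}\text{rate}\cdot(\tau\log\tau-\tau+1).$$
The summands are nonnegative. Fix $z_*\ge0$. When a miner with $z_i\le z_*+1$ mines, $\tau$ is bounded away from $1$, by Lemma 5(1). Hence $\langle\#\{i:z_i\le z_*+1\}\rangle\le C_{z_*}J_0$.

Now take $f(z)=q(z\vee z_*)$, so that $\|f\|=\sqrt{q(z_*)}$. With $\eta=(\gamma+\delta)(v(\gamma+\delta)-v_0)>0$, we have $\mathcal Af\ge\eta q-C\mathbf 1_{z\le z_*+1}$. Inequality (3.5), with $H$ the identity, gives
$$\eta Q\le C_{z_*}J_0+CK+C\sqrt{q(z_*)}\,Q .$$
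For a large fixed $z_*$ this yields $Q\le C(J_0+K)$. Combining with (3.8) proves the lemma. ∎

The second estimate shows that little of $Z$ is carried by miners close to $y=0$. Put
$$M=\sum_{0\le z_i\le L}\frac{z_i}{L}e^{-\gamma z_i},\qquad V(y)=\tfrac1N\#\{i:y_i>y\}.$$

**Lemma 9.** *With probability at least $1-N^{-1/5}$, we have $M\le CL^{-1/5}(1+Z)$ for all $x$. Consequently $\langle M|R|\rangle\le CL^{-1/5}K\log^2L$.*

*Proof.* Apply Lemma 3(2) and (3) over the preceding time interval of length $L^{1/2}$, with $d=L^{1/4}$. With the stated probability,
$$U_{n-1}\le e^\gamma(1+CL^{-1/4})U_n+e^{-\gamma L^{1/4}}\quad\text{for all }n.$$
Let $D=\lfloor L^{1/5}\rfloor$ and $a(y)=e^{\gamma y}V(y)$. Iterating $D$ times gives $a(y)\le2a(y+D)+L^{-1}$ for $0\le y\le D$. Hence
$$\sum_{y_i\le D}e^{-\gamma z_i}\le\frac{\gamma}{L^3}\int_{-\infty}^Da\le\frac{C}{L^3}+\frac{C}{L^3}\int_D^{2D}a\le\frac C{L^3}+C\sum_{y_i>D}e^{-\gamma L+\gamma(y_i\wedge2D)}\le\frac C{L^3}+\frac{CZ}{D}.$$
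The last step uses Lemma 5(1) and the monotonicity of $W_L$. Since $(z/L)e^{-\gamma z}\le CW_L(z)/y$, the miners with $y_i>D$ contribute at most $CZ/D$ to $M$. This proves the first claim.

Splitting at $y=1$ instead shows that $M\le C(1+Z)$ always. The second claim then follows from Lemma 8. ∎

Our remaining test functions are built from the heat kernel on $[0,L]$. For $s\ge1$ let
$$k_s(y)=\frac2L\sum_{j\ge1}j\beta\sin(j\beta y)\,e^{-(j^2-1)\beta^2s/2},\qquad g_s(y)=\sqrt{\tfrac2\pi}\,\frac{y}{s^{3/2}}\,e^{-y^2/2s}.$$
Note that $\int_0^\infty yg_s(y)\,dy=1$. Let $k_\infty$ be the term $j=1$ of $k_s$, so that $L^3e^{-\alpha z}k_\infty(y)=2\pi^2w(z)/A$. Define
$$f_s(z)=L^3e^{-\alpha z}(k_s-k_\infty)(y)\,\mathbf 1_{0\le z\le L},\qquad X_s=S(f_s).$$
Choose $J$ with $2^J\in(L/4,L/2]$. Let $I_0=[-1,1]$, let $I_j=(2^{j-1},2^j]$ for $1\le j\le J$, and put
$$Y_j=L^34^{-j}\sum_{y_i\in I_j}e^{-\gamma z_i}.$$

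**Lemma 10** (Kernel estimates).

1. *On $[0,L]$ we have $k_s\ge0$, and $k_s(y)\le Ce^{-y^2/4s}$ if $s\le L^2$. For fixed $s$, $k_s\to g_s$ locally uniformly. For $1\le j\le J$, $Y_j\le C\bigl((X_{4^j})_++Z\bigr)$.*
2. *We have $\|f_s\|\le Ce^{-s/L^2}$, $\ f_s\ge-Ce^{-s/L^2}W_L$, $\ |f_s|\le CL^3s^{-3/2}W_L$ and $\int_1^\infty|X_s|\,ds\le CL^3M$.*
3. *There is a deterministic convex combination $\bar Y_s$ of $Y_0,\dots,Y_J$ such that*
$$|S(\mathcal Af_s)-\lambda e^\alpha\partial_sX_s|\le Cs^{-3/2}\bar Y_s+Ce^{-s/2L^2}\Bigl(\frac{Z}{L^2\log L}+S(q)\Bigr).$$

*Proof.* See Section A.4. ∎

### 3.4. The main estimate

Define convex functions $H_+$ and $H_1$, both vanishing at $0$, by
$$H_+'(X)=\min(X_+,L^{1/10}),\qquad H_1'(X)=\max(-1,\min(X,1)).$$

**Proposition 11.** *We have*
$$K\le CL^{-3},\qquad \Theta^*:=\max_{0\le j\le J}\langle H_+(Y_j)\rangle\le C, \tag{3.9}$$
$$\lim_{j\to\infty}\limsup_{N\to\infty}L^3\langle\nu(W_L\mathbf 1_{y>2^j})\rangle=0, \tag{3.10}$$
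$$\limsup_{N\to\infty}\langle H_1(X_s)\rangle\le Cs^{-1/2},\qquad s\ge1. \tag{3.11}$$

#### 3.4.1. A differential inequality

Let $H$ be either of the two functions. Put $\Theta(s)=\langle H(X_s)\rangle$ and $B=L^3K\ge1$. Comparing $Y$ with $|X|$ shows that
$$|H'(X)|\,Y\le2H(X)+2H_+(Y),\qquad Y\ge0. \tag{3.12}$$
We have $\Theta'(s)=\langle H'(X_s)\partial_sX_s\rangle$. Use Lemma 10(3) to replace $\partial_sX_s$, and then apply (3.5) with $f=f_s$. By (3.12), Jensen's inequality for $\bar Y_s$ and the bound $\langle Z^2\rangle\le C$, we obtain
$$-\Theta'(s)\le C\rho(s)\bigl(\Theta(s)+\Theta^*+1\bigr)+C\varepsilon(s)+C\bigl\langle\bigl(H'(X_s)\nu(f_s)\bigr)_-\bigr\rangle,$$
where
$$\rho(s)=s^{-3/2}+\frac{e^{-s/2L^2}}{L^2\log L},\qquad\varepsilon(s)=L^{1/10}\bigl(\langle|X_sR|\rangle+e^{-s/2L^2}Q\bigr).$$
Lemmas 8, 9 and 10(2) give $\int_1^\infty\varepsilon\le CL^{-1/10}B\log^2L\le CL^{-1/11}B$. Also $\int_1^\infty\rho\le C$, and $\Theta(s)\to0$ as $s\to\infty$ with $N$ fixed. Gronwall's inequality yields
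$$\Theta(s)\le C\Bigl(\frac1{\sqrt s}+\frac1{\log L}\Bigr)(1+\Theta^*)+\frac{CB}{L^{1/11}}+C\int_s^\infty\bigl\langle\bigl(H'(X_r)\nu(f_r)\bigr)_-\bigr\rangle dr. \tag{3.13}$$

#### 3.4.2. Proof of (3.9) and (3.10)

Take $H=H_+$. Since $0\le H_+'\le L^{1/10}$, the lower bound on $f_r$ in Lemma 10(2) bounds the last term of (3.13) by $CL^{-9/10}B$. By Lemma 10(1), for $j\ge1$,
$$\langle H_+(Y_j)\rangle\le C+C\bigl(2^{-j}+1/\log L\bigr)(1+\Theta^*)+CL^{-1/11}B .$$
For $j$ above a fixed $j_0$, the coefficient of $\Theta^*$ is at most $1/2$. For $j\le j_0$, both $Y_j$ and $\int Y_j\,dx$ are bounded, because $L^3Ne^{-\gamma L}=1$. Since $\Theta^*$ is finite, it follows that
$$\Theta^*\le C+CL^{-1/11}B. \tag{3.14}$$

Choose $j_2$ with $2^{j_2}\in[\log^2L,2\log^2L)$. Then $V(2^{j_2})\le Z/(NW_L(L-2^{j_2}))\le L^{-10}Z$. Group the pairs in $\nu$ according to the position of the lower miner. For $0\le j_1<j_2$ this gives
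$$L^3\langle\nu(W_L\mathbf 1_{y>2^{j_1}})\rangle\le C\sum_{j_1<j\le j_2}8^j\langle Y_jV(2^{j-1})\rangle+CL^{-7}. \tag{3.15}$$
Also $L^3\langle\nu(W_L\mathbf 1_{y\le1})\rangle\le C$.

For $j\ge1$ we have $Y_j\le CL^3Z$. So (3.3) gives
$$\langle Y_j\rangle\le\langle\min(1,CL^3Z)\rangle+2\Theta^*\le C\log L+2\Theta^*.$$
Taking $j_1=0$ and $V\le1$ in (3.15), we get $B\le C(1+\Theta^*)\log^7L$. With (3.14), this proves $\Theta^*\le C$.

We now improve the bound on $V$. With $\epsilon_l=4^le^{-\gamma2^{l-1}}$,
$$V(2^{j-1})\le\sum_{l=j}^{j_2}\min(1,\epsilon_lY_l)+L^{-10}Z,\qquad\min(1,\epsilon_lY_l)\le(\epsilon_l+L^{-1/10})H_+'(Y_l).$$
By (3.12), $\langle Y_jH_+'(Y_l)\rangle\le4\Theta^*$. The right side of (3.15) is therefore at most $C\sum_{l>j_1}8^l\epsilon_l+o(1)$. This series converges, which proves $B\le C$ and (3.10).

#### 3.4.3. Proof of (3.11)

Take $H=H_1$ in (3.13). Since $|H_1'|\le1$ and $|f_r|\le CL^3r^{-3/2}W_L$, the last term is at most $CBs^{-1/2}$. Now apply (3.9). ∎

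## 4. Convergence of the finite-miner profile

Let $x_0=x_0(h)$ be the unique $x$ at which $Z=1$. Define the constant $y_0$ and the *front position* $\xi$ by
$$e^{\gamma y_0}=\frac{2\pi^2}{A^2(e^\gamma-1)},\qquad\xi=x_0-L+y_0. \tag{4.1}$$

**Theorem 12.** *In equilibrium, as $N\to\infty$,*
$$\sup_n|\varphi^N_n-\Phi(n-\xi)|\to0\quad\text{in probability}, \tag{4.2}$$
*and the fractional part of $\xi$ converges in law to the uniform distribution. If instead all miners start at height $0$, then*
$$\inf_{x\in\mathbb R}\sup_n|\varphi^N_n(t)-\Phi(n-x)|\to0\quad\text{in probability as }\min(N,t)\to\infty. \tag{4.3}$$

**Remark 13.** Theorem 1 corresponds to taking $N\to\infty$ before $t\to\infty$ in (4.3). A statement such as (4.2) is called a strong selection principle. Berestycki and Tough [6] proved one for $N$-branching Brownian motion, also by combining stationarity with a steepness comparison. For a class of systems containing ours, Jonckheere and Shneer [13] show that the stationary limit is a travelling wave, under hypotheses that include propagation of chaos in equilibrium.

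### 4.1. Outline of proof of Theorem 12

Lemma 14 shows that $\xi$ moves at speed $v_0$ over bounded times. Together with Lemma 4, this forces the equilibrium profile to be a wave, and (3.11) identifies its position. For (4.3), Lemma 4 traps the profile between two translates of the wave. We then prove a lattice version of the Liouville property of [3].

### 4.2. Motion of the front

**Lemma 14.** *In equilibrium, the following limits hold in probability as $N\to\infty$. First, $Z(x_0+r)\to e^{-\gamma r}$ locally uniformly in $r$. Second, $\xi(t)-\xi(0)\to v_0t$ for each fixed $t$.*

*Proof.* Lemma 5 and (3.2) give
$$|\partial_xZ+\gamma Z|\le C\bigl(M+Z/\log L+(L^2+Z)S(q)\bigr).$$
On the interval $\{x:\epsilon\le Z\le1/\epsilon\}$, which has length at most $C_\epsilon$, we have $\Pi\ge e^{-1/\epsilon}$. By Lemma 8 and (3.9), $L^2Q\to0$. With Lemma 9, it follows that the integral of $|\partial_x\log Z+\gamma|$ over this interval tends to $0$ in probability. This proves the first claim.

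Let $\Pi_t(x)$ denote $\Pi$ evaluated at $(x+ct,h(t))$. Dynkin's formula gives $\Pi_t-\Pi_0=D_t+\mathcal M_t$, with $\mathcal M_t$ a martingale. By stationarity and (3.7),
$$\mathbb E\int|D_t|\,dx\le t\langle|R|\rangle\to0,\qquad\mathbb E\int\mathcal M_t^2\,dx\le CtQ\to0.$$
As $|\Pi_t-\Pi_0|\le1$, we get $\mathbb E\int(\Pi_t-\Pi_0)^2dx\to0$. By the first claim, $\Pi_t$ and $\Pi_0$ are uniformly close to the translates of $\exp(-e^{-\gamma x})$ by $x_0(h(t))-ct$ and $x_0(h(0))$. The difference of these two translations therefore tends to $0$. ∎

### 4.3. Proof of Theorem 12

#### 4.3.1. Proof of (4.2)

Shift the heights by an integer so that $\xi(0)\in[0,1)$. Let $(\theta,u)$ be a subsequential limit in law of $(\xi(0),U(0))$. By stationarity and Lemma 14, the law of $\theta$ modulo $1$ is invariant under every rotation. Hence $\theta$ is uniform.

Let $u(t)$ solve (2.1) with initial value $u$. By Lemmas 3 and 14, the sequence $(u_{n+j}(j/v_0))_n$ has the same law as $u$ for each integer $j\ge1$. By Lemma 4, $u_n=W(n-\sigma_n)$, where $\sigma_n$ increases to some $\sigma\in[-\infty,\infty]$.

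Thus $u\le W(\cdot-\sigma)$, and for each $\sigma'<\sigma$ we have $u_n\ge W(n-\sigma')$ for large $n$. Lemma 3(1) then gives $u_{n+j}(j/v_0)\to W(n-\sigma)$ as $j\to\infty$. So $u$ has the law of $W(\cdot-\sigma)$. In particular, $\sigma_n$ is almost surely constant in $n$.

It remains to show that $\sigma=\theta$. Let $r$ be an independent uniform variable on $[0,1]$. Fix $s$, and evaluate $X_s$ at $x=x_0+r$, where $\Pi\ge e^{-1}$:
$$X_s=\frac1N\sum_{0\le y_i\le L}e^{\gamma y_i+(\gamma-\alpha)z_i}k_s(y_i)-\frac{2\pi^2}{A}S(w\mathbf 1_{[0,L]}).$$
If $S(q)<1$, no miner has $z_i\le0$, and Lemma 5(2) gives $|S(w\mathbf 1_{[0,L]})-Z|\le CS(q)$. Since $Q\to0$, Lemma 14 shows that $S(w\mathbf 1_{[0,L]})\to e^{-\gamma r}$ in probability.

By Lemma 10(1), the miners with $y_i>2^{j_1}$ contribute at most $C\sum_{j>j_1}4^je^{-4^{j-2}/s}Y_j+o(1)Z$ to the first sum. By (3.9), this is small in probability for large $j_1$, uniformly in large $N$. Hence $X_s$ converges in law to
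$$\hat X_s=\sum_{n:\,\hat y_n>0}g_s(\hat y_n)e^{\gamma\hat y_n}(u_{n-1}-u_n)-\frac{2\pi^2}Ae^{-\gamma r},\qquad\hat y_n=n-\theta+y_0-r .$$
By (3.11), $\mathbb EH_1(\hat X_s)\le Cs^{-1/2}$, so $\hat X_s\to0$ in probability as $s\to\infty$.

If $\sigma=\pm\infty$, the sum in $\hat X_s$ vanishes, so this event has probability zero. For finite $\sigma$, Lemma 2 and (4.1) show that the sum converges, as $s\to\infty$, to
$$A(e^\gamma-1)e^{\gamma(\sigma-\theta+y_0-r)}=\frac{2\pi^2}Ae^{\gamma(\sigma-\theta-r)}.$$
Hence $\sigma=\theta$ almost surely. The profiles are monotone and $W$ has limits $1$ and $0$, so pointwise convergence implies uniform convergence. This proves (4.2).

#### 4.3.2. Proof of (4.3)

Take any sequence $N,t\to\infty$, and let $m$ be the least $n$ with $U_n(t)\le1/2$. Along a subsequence, the array $(U_{m+n}(t-j))_{n\in\mathbb Z,\,j\ge0}$ converges in law. By Lemma 3, the limit consists of the values $u(-j)$ of a solution of (2.1) on $(-\infty,0]$, and $u_{-1}(0)\ge1/2\ge u_0(0)$. It suffices to show that $u(0)$ is almost surely a translate of $W$.

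From here on, $t\le0$ denotes the time of this solution. Write $u_n(t)=W(n-v_0t-\sigma_n(t))$. By Lemma 4, $\sigma_n(-j)$ is nondecreasing in $n$. Couple the system with one in equilibrium. Lemma 4 and (4.2) then give $u(-j)\preceq W(\cdot-\theta)$ for some finite random $\theta$.

Since $u(-j)$ is not identically $0$ or $1$, this confines all the $\sigma_n(-j)$ to an interval of length one. By order preservation, the same interval contains $\sigma_n(t)$ for all $t\ge-j$. Thus $|\sigma_n(t)-\sigma_0(0)|\le1$ for all $n$ and $t\le0$. We fix a realisation and allow constants to depend on it.

Put $y=n-v_0t$, $a_n=e^{\gamma y}u_n$ and $G(s,t)=\sum_ng_s(y)a_n(t)$. By (1.1) and (2.1),
$$\dot a_n=v_0(a_{n-1}-a_n)-\omega u_na_n .$$
Moreover, $a_n\le e^{\gamma y}$ for $y<0$, and $a_n=Aye^{\gamma\sigma_n}+O(1)$ for $y\ge0$. Hence $u_na_n\le Ce^{-\gamma|y|/2}$. We have $\partial_sg_s=g_s''/2$ and $|g_s(y)|\le|y|s^{-3/2}$, and $|g_s^{(i)}(y)|\le Cs^{-1-i/2}e^{-y^2/4s}$ for $i\le3$. It follows that $|\partial_sG|\le C/s$ and
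$$(\partial_t-v_0\partial_s)G=v_0\sum_na_n\Bigl(g_s(y+1)-g_s(y)-g_s'(y)-\tfrac12g_s''(y)\Bigr)-\omega\sum_ng_s(y)u_na_n=O(s^{-3/2}).$$

Integrating gives $|G(s,t)-G(s+v_0r,t-r)|\le Cs^{-1/2}$ for all $r\ge0$. For $s'\ge s$, the bound on $\partial_sG$ shows that $G(s+v_0r,t-r)-G(s'+v_0r,t-r)\to0$ as $r\to\infty$. Therefore
$$|G(s,t)-G(s',t)|\le Cs^{-1/2},\qquad s'\ge s\ge1. \tag{4.4}$$
On the other hand,
$$G(s,t)=A\sum_{y>0}yg_s(y)e^{\gamma\sigma_n(t)}+O(s^{-1/2}).$$
The weights $yg_s(y)$ sum to $1+O(s^{-1/2})$, and those with $y\le\sqrt s$ sum to at least $C^{-1}$. Take $t=-j$, put $\bar\sigma_j=\lim_n\sigma_n(-j)$, and let $s'\to\infty$ in (4.4). With $\sqrt s=n+v_0j$, monotonicity gives
$$0\le\bar\sigma_j-\sigma_n(-j)\le\frac{C}{n+v_0j}\qquad\text{whenever }n+v_0j\ge1 .$$
For $\epsilon>0$, Lemma 3(1) on the interval $[-j,0]$ now yields
$$W(n-\bar\sigma_j+\epsilon)-C_\epsilon\,j^{-1/2}e^{-\gamma n}\le u_n(0)\le W(n-\bar\sigma_j).$$
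Let $j\to\infty$ along a subsequence on which $\bar\sigma_j$ converges, and then let $\epsilon\to0$. This shows that $u(0)$ is a translate of $W$. ∎

## 5. Three-term expansion of the shift in speed

**Theorem 15.** *For all $\lambda,\omega>0$, as $N\to\infty$,*
$$v_0-v_N=\frac{\pi^2\gamma v_0}{2}\left(\frac1{(\log N)^2}-\frac{6\log\log N+2\kappa+o(1)}{(\log N)^3}\right), \tag{5.1}$$
*where, with $A$ as in Lemma 2 and $\gamma_{\mathrm E}$ Euler's constant,*
$$\kappa=\log\frac{A^2(e^\gamma-1)}{2\pi^2\gamma^3}+\gamma_{\mathrm E}-\frac\gamma3-\frac{\gamma e^\gamma}{e^\gamma-1}.$$
*Equivalently, (1.2) holds.*

**Remark 16.** Since $\gamma v_0=\gamma^2v''(\gamma)$, the first term of (5.1) is the Brunet–Derrida correction [8]. For this model it is derived formally in [7, Section 6], and a proof of such slow convergence is left open in [1]. Bérard and Gouéré [2] proved the first term for branching random walks with selection. Mercer [17] proved it for Brownian particles with rank-based selection, assuming that a top fraction of the particles is never removed. For the Fisher-KPP equation with small noise, Mueller, Mytnik and Quastel [18] obtained it with an error of order $\log\log N/(\log N)^3$. Maillard [15] described the fluctuations of $N$-branching Brownian motion on the time scale $(\log N)^3$. None of these results gives the second or third term of the asymptotic speed. Our theorem concerns only the model of Section 2.

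### 5.1. Proof of Theorem 15

#### 5.1.1. Reduction to the profile

Let $f=w\mathbf 1_{z>L}$. Since $\mathcal Aw=0$, we have $\mathcal Af=-\chi$. Also $|S(f)|\le CL^{-3}$, and $\|f\|$ is exponentially small in $L$. So (3.5), Lemma 8 and (3.9) give $\langle S(\chi)+\nu(f)\rangle=o(L^{-3})$. By (3.4),
$$v_N=c-\langle\nu(W_L+f)\rangle+o(L^{-3}). \tag{5.2}$$

For each pair, substitute $x=L-y+h_i\wedge h_j$. This gives
$$L^3\langle\nu(W_L+f)\rangle=\omega\int e^{\gamma L}(W_L+f)(L-y)\,p_N(y)\,dy,$$
where
$$p_N(y)=\mathbb E\binom N2^{-1}\sum_{i<j}\Pi(L-y+h_i\wedge h_j).$$
The factor $e^{\gamma L}(W_L+f)(L-y)$ converges locally uniformly to $Aye^{\gamma y}$. For $y<0$, its modulus is at most $C|y|e^{\gamma y/2}$.

The fraction of pairs with $h_i\wedge h_j=n$ is $U_{n-1}^2-U_n^2+O(1/N)$. Also $L-y+n=x_0+(n-\xi+y_0-y)$. Lemma 14, (4.2) and the uniform limit of the fractional part of $\xi$ therefore give
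$$p_N(y)\to\int\bigl(W(\zeta-1)^2-W(\zeta)^2\bigr)\exp\bigl(-e^{\gamma(y-y_0-\zeta)}\bigr)\,d\zeta .$$
Since $0\le p_N\le1$, dominated convergence applies on each half-line $y\le2^j$. The remaining part of the integral is controlled by (3.10). We may thus pass to the limit in the whole integral.

#### 5.1.2. Evaluation of the constant

The substitution $\tau=e^{\gamma(y-y_0-\zeta)}$ gives
$$\int ye^{\gamma y}\exp\bigl(-e^{\gamma(y-y_0-\zeta)}\bigr)\,dy=\frac1\gamma e^{\gamma(y_0+\zeta)}\Bigl(y_0+\zeta-\frac{\gamma_{\mathrm E}}\gamma\Bigr).$$
By (2.3), for any real $d$,
$$\omega\int e^{\gamma\zeta}(\zeta+d)\bigl(W(\zeta-1)^2-W(\zeta)^2\bigr)d\zeta=\frac{v_0A}2(e^\gamma-1)\Bigl(d+\frac13+\frac{e^\gamma}{e^\gamma-1}\Bigr).$$
Using (4.1), we conclude that
$$L^3\langle\nu(W_L+f)\rangle\to\frac{\pi^2v_0}\gamma\,\ell,\qquad\ell=y_0-\frac{\gamma_{\mathrm E}}\gamma+\frac13+\frac{e^\gamma}{e^\gamma-1}.$$
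With (3.1) and (5.2), this gives
$$v_0-v_N=\frac{\pi^2v_0}{2\gamma(L-\ell)^2}+o(L^{-3}).$$
Finally, $\gamma(L-\ell)=\log N+3\log\log N+\kappa+o(1)$. This proves (1.2), and expanding the square gives (5.1). ∎

## Appendix A. Proofs

### A.1. Proof of Lemma 2

Start from any translate. Put $a=e^{\gamma z}W$, $\iota=\omega Wa/v_0$ and $I(z)=\int_{-\infty}^z\iota$. Equation (2.2) becomes $a'(z)=a(z)-a(z-1)+\iota(z)$. Integrating from $-\infty$ gives
$$I(z)=a(z)-\int_{z-1}^za=\int_0^1(1-\tau)\,a'(z-\tau)\,d\tau. \tag{A.1}$$
Hence $a'=\mu*a'+I+\iota$, where $\mu(d\tau)=\tau\mathbf 1_{[0,1]}d\tau$ has mass $1/2$. Since $a'$ is bounded on left half-lines,
$$a'=\sum_{k\ge0}\mu^{*k}*(I+\iota).$$
For $k\ge1$ the measure $\mu^{*k}$ has density at most $2^{1-k}$. So $0<a'\le4I+\iota$.

Let $\epsilon\in(0,1)$. For large $z$ we have $\iota\le\epsilon^2a$, and therefore $(\epsilon a+I)'\le4\epsilon(\epsilon a+I)$. Thus $a$ grows subexponentially, and $\iota=O(e^{-\gamma z/2})$ at $+\infty$.

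Choose $\delta\in(0,\gamma/4]$ with $\int e^{2\delta\tau}\mu(d\tau)<1$. The series gives $a'=2I(\infty)+O(e^{-2\delta z})$, so $a=2I(\infty)z+\text{const}+O(e^{-2\delta z})$. Exactly one translation removes the constant.

For that translate $A=2I(\infty)$, which is the first identity in (2.3). By (A.1), as $T\to\infty$,
$$\int_{-\infty}^TI=\int_0^1(1-\tau)\,a(T-\tau)\,d\tau=A\Bigl(\frac T2-\frac16\Bigr)+o(1).$$
Integration by parts gives $\int z\iota=A/6$, which is the second identity. Relations of this type for the Fisher-KPP equation appear in [5]. ∎

### A.2. Proof of Lemma 3

The difference of two solutions solves a linear equation with potential $\omega(1-u_n-\tilde u_n)\le\omega$. Hence
$$(u_n-\tilde u_n)_+(t)\le\sum_{k\ge0}e^{(\omega-\lambda)t}\frac{(\lambda t)^k}{k!}\,(u_{n-k}-\tilde u_{n-k})_+(0).$$
This gives order preservation and continuity. By (1.1), the coefficient equals $e^{-\gamma(k-v_0t)}\mathbb P(\mathrm{Poisson}(v_0t)=k)$, which is at most $Ct^{-1/2}e^{-\gamma(k-v_0t)}$. Summing over $k\ge n-y$ proves (1).

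Part (2) is an analogue of Hamilton's gradient estimate [12]. Fix $m\in\mathbb R$ and put $D_n=\lambda tu_{n-1}-(n-m)u_n$. A direct computation gives
$$\dot D_n=\lambda(D_{n-1}-D_n)+\omega(1-u_n)D_n-\omega\lambda t\,u_{n-1}(u_{n-1}-u_n).$$
Since $u_{n-1}\ge u_n$, $D$ is a subsolution of the linear equation obtained by dropping the last term. The function $\bar D_n=\gamma^{-1}e^{\gamma(m+v_0t-n)}$ is a supersolution.

We have $D_n\le\bar D_n$ at $t=0$. For very negative $n$ it holds at all times, because there $D_n=m+\lambda t-n$. Induction on $n$ gives $D_n\le\bar D_n$ everywhere. Taking $m=n-v_0t-d$ proves (2).

For (3), the drift of $U_n$ is the right side of (2.1) with $\omega$ replaced by $\omega N/(N-1)$. Its martingale part has variance at most $Ct/N$. Gronwall's inequality gives $\sup_n\mathbb E|U_n(t)-u_n(t)|\le Ce^{Ct}N^{-1/2}$.

Partition $\mathbb Z$ into at most $N^{1/8}+1$ intervals, on each of which $u(t)$ varies by at most $N^{-1/8}$. Both sequences are monotone with the same limits at $\pm\infty$. So it suffices to bound the error by $N^{-1/8}$ at the finite endpoints. Markov's inequality and a union bound prove (3). ∎

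### A.3. Proof of Lemma 5

Equation (2.2) gives $\omega W\le v_0\Phi'/\Phi\le\lambda+\omega$. Lemma 2 gives $W\asymp(1+z)e^{-\gamma z}$ on $z\ge0$.

On $[0,L]$ write $W_L=Wm=w+\varrho m$, where $m(z)=e^{(\gamma-\alpha)z}\sin(\beta z)/(\beta z)$. Then
$$m\asymp1-z/L,\qquad m'/m\le CL^{-2},\qquad|m-1|+|m'|\le CL^{-2}(1+z)^2 .$$
In particular, $-W_L'/W_L\ge\omega\Phi(0)/v_0-CL^{-2}$ on $(0,L)$. So $-\psi'\ge C^{-1}W_L=C^{-1}(1-e^{-\psi})$ on $\mathbb R$, and (1) follows.

On $[0,L]$, the function $\psi-w=\varrho m+(\psi-W_L)$ and its derivative are $O(q)$. Also $w'+\gamma w=O(e^{-\gamma z})$. This proves (2).

For (3), let $E=\mathcal AW_L-\omega W_L^2$, and let $\mathcal A_0$ be $\mathcal A$ with $c$ replaced by $v_0$. Then $\mathcal A_0W=\omega W^2$ and $\mathcal A_0(ze^{-\gamma z})=0$, so $\mathcal A_0\varrho=\omega W^2$. We consider four ranges.

- For $z<0$, $E=(c-v_0)W'=O(L^{-2}\Phi)$.
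- For $0<z<1$, the bounds on $m$ give $E=O(L^{-2})$.
- For $1<z<L$, $E=\mathcal A(\varrho m)-\mathcal A_0\varrho+\omega W^2(1-m^2)=O(L^{-2}q)$.
- For $z>L$, $E=\lambda W_L(z-1)=\chi+O(e^{-(\gamma+2\delta)z})=\chi+O(L^{-2}q)$.

Since $\Phi_L\ge\Phi(0)$ on $z\ge0$ and $\Phi_L=1$ on $z\ge L$, this proves (3). ∎

### A.4. Proof of Lemma 10

#### A.4.1. Proof of (1)

Poisson summation gives
$$k_s(y)=e^{\beta^2s/2}\sum_{m\in\mathbb Z}g_s(y+2mL).$$
This yields the Gaussian bound and the convergence to $g_s$. It also identifies $\frac12e^{-\beta^2s/2}k_s(y)$ as the density of the time at which Brownian motion started from $y$ leaves $(0,L)$ through $0$. This density is positive for $0<y<L$ and increases with $L$.

Comparison with the interval of length $2^{j+1}$ and Brownian scaling give $k_{4^j}\ge C^{-1}4^{-j}$ on $I_j$. Since $w\le CW_L$ on $[0,L]$, the bound on $Y_j$ follows.

#### A.4.2. Proof of (2)

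Put $\tilde k_s=k_s-k_\infty$. Use the sum over $m$ for $s\le L^2$ and the sine series for $s\ge L^2$. For $0\le y\le L+1$ and $0\le i\le3$, we obtain
$$|\partial_y^i\tilde k_s(y)|\le C\bigl(s^{-1-i/2}e^{-y^2/4s}+L^{-2-i}\bigr)e^{-s/L^2}. \tag{A.2}$$
For $y\ge L/4$, the bracket is at most $CL^{-2-i}$.

The function $\tilde k_s$ vanishes at $0$ and $L$, and $W_L\ge C^{-1}\min(y,z)e^{-\gamma z}$ on $[0,L]$. Hence
$$|f_s|\le C(L^3s^{-3/2}+1)e^{-s/L^2}W_L .$$
This gives the stated bound on $|f_s|$, and the lower bound on $f_s$ for $s\ge L^2$. For $s\le L^2$, the lower bound follows from $k_s\ge0$.

For $z\le L/2$, (A.2) gives $|f_s|\le Cze^{-\gamma z}e^{-s/L^2}$. For $z\ge L/2$, it gives $|f_s|\le CL^3e^{-\gamma z}e^{-s/L^2}$. These two estimates bound $\|f_s\|$.

The first of them also gives $\int_1^\infty|f_s|\,ds\le CL^2ze^{-\gamma z}$ for $z\le L/2$. The same bound holds for $z\ge L/2$, because $\int_1^\infty|\tilde k_s(y)|\,ds\le C$. To see this, use (A.2) with $i=0$ for $s\le y^2$, and $|\tilde k_s(y)|\le Cys^{-3/2}$ for $s\ge y^2$. Summing over miners gives $\int_1^\infty|X_s|\,ds\le CL^3M$.

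#### A.4.3. Proof of (3)

Let $\hat f_s$ be $f_s$ without the indicator, and put $b=\lambda e^\alpha$. The equation $c=v(\alpha+i\beta)$ says that $c=b\sin\beta/\beta$ and $c\alpha+\lambda-\omega=b\cos\beta$. Also $\partial_s\tilde k_s=\frac12(\tilde k_s''+\beta^2\tilde k_s)$. Therefore
$$\mathcal A\hat f_s-b\,\partial_s\hat f_s=bL^3e^{-\alpha z}\Bigl[\tilde k_s(y+1)-\Bigl(\cos\beta+\frac{\beta^2}2\Bigr)\tilde k_s(y)-\frac{\sin\beta}\beta\tilde k_s'(y)-\frac12\tilde k_s''(y)\Bigr].$$
By Taylor's formula and (A.2), for $0\le y\le L$ the bracket has modulus at most
$$C\bigl(s^{-5/2}e^{-y^2/4s}+L^{-5}\bigr)e^{-s/2L^2}.$$

The indicator has two effects. On $0<z<1$ it adds $-\lambda\hat f_s(z-1)=O(e^{-s/L^2})$, which is covered by the term $S(q)$. Outside $[0,L]$, the only nonzero contribution is on $L<z<L+1$. It equals $\lambda f_s(z-1)=O(L^3e^{-\gamma z}s^{-3/2})$, which is covered by $s^{-3/2}Y_0$.

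The miners in $I_0$ thus contribute at most $Cs^{-3/2}Y_0$. For $j\ge1$, those in $I_j$ contribute at most
$$Cs^{-3/2}\bigl(4^js^{-1}e^{-4^{j-2}/s}+4^jL^{-2}\bigr)Y_j .$$
The coefficients in brackets have a bounded sum over $j\le J$. Normalising them, with weight one on $Y_0$, defines $\bar Y_s$.

The remaining miners have $0\le z_i\le3L/4$, and they contribute at most $CL^{-2}e^{-s/2L^2}\sum e^{-\gamma z_i}$. Inequality (3.2) completes the proof. ∎
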